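\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{esint}
\usepackage{mathrsfs}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand*{\R}{\mathbf{R}}
\newcommand*{\CC}{\mathbf{C}}
\newcommand*{\B}{\mathcal{B}}
\newcommand*{\Bhat}{\widehat{\mathcal{B}}}
\newcommand*{\E}{\mathcal{E}}
\newcommand*{\Nd}{\mathcal{N}}
\newcommand*{\Om}{\Omega}
\newcommand*{\de}{\partial}
\newcommand*{\dbar}{\bar\partial}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Id}{Id}

\title[Sharp Poincar\'e inequalities for constant rank operators]{Sharp Poincar\'e inequalities for constant rank operators on strongly convex domains}
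\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\B$ be a homogeneous operator of order $k$ with constant coefficients, elliptic or of constant rank, and let $\Om$ be a ball or any smooth strongly convex domain. We prove that $\|\B u\|_{L^2(\Om)}$ controls $u$ in $H^s(\Om)$, modulo the kernel of $\B$, if and only if $s\le k-\rho/2$. Here $\rho$ is a rational number which is read off the complex symbol and does not depend on $\Om$. Korn's inequality corresponds to $\rho=0$, and the gain of half a derivative for $\dbar$ to $\rho=1$.

In dimension $n\ge3$ the number $\rho$ is unbounded on first order elliptic operators, and the Poincar\'e inequality with the same ball on both sides fails, in $BV^\B$ and in every $L^p$. This answers a question of Irving, Li and Rai\c{t}\u{a}.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main result}
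A key tool in Franceschini's partial regularity theorem for $BV^\B$ minimizers \cite{Fra23} is the inequality
\[
\inf_{\B h=0}\|u-h\|_{L^1(B_{1/2})}\le C\,|\B u|(B_1),
\]
valid for every elliptic $\B$ of order one. It comes from the fundamental principle of Ehrenpreis and the open mapping theorem, and it requires a smaller ball on the left. Irving, Li and Rai\c{t}\u{a} \cite{ILR26} extended the regularity theorem to constant rank operators of any order $k$, through a modular inequality in which the ball shrinks as well. They ask whether, for $\Om$ a ball,
\begin{equation}\label{eq:question}
\inf_{\B h=0}\|\nabla^j(u-h)\|_{L^p(\Om)}\le C\|\B u\|_{L^p(\Om)}\quad\text{for all }u\in C^\infty(\overline\Om).
\end{equation}
Their question concerns $1\le j<k$ and $1\le p\le\infty$, and they report that its natural variants are open too, even for elliptic operators.

We show that the answer is negative, and we find the optimal estimate that replaces \eqref{eq:question} in the $L^2$ scale, for every constant rank operator. The statement needs a few definitions.

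\subsubsection{The operator $\B$} Let $n\ge2$ and $k\ge1$, and let
\[
\B=\sum_{|\alpha|=k}B_\alpha\de^\alpha\ne0,\qquad \Bhat[\zeta]:=\sum_{|\alpha|=k}\zeta^\alpha B_\alpha,\qquad B_\alpha\colon\CC^m\to\CC^N\text{ linear}.
\]
We assume that $\B$ has \emph{constant rank}: the rank of $\Bhat[\xi]$ is the same for all $\xi\in\R^n\setminus\{0\}$. If this rank is $m$, then $\B$ is \emph{elliptic}. We work with the transposed symbol
\[
P(\zeta):=\Bhat[\zeta]^T\colon\CC^N\to\CC^m,\qquad\zeta\in\CC^n.
\]
Complex scalars are only a convenience. For a real operator one takes real parts, and a complex operator is a real one on $\R^{2m}$.

\subsubsection{Domains and spaces} A bounded convex open set $\Om\subset\R^n$ is \emph{strongly convex} if $\de\Om$ is smooth with positive principal curvatures. For $s\in\R$, $H^s(\Om)$ is the space of restrictions of elements of $H^s(\R^n)$. An infimum over $\B h=0$ runs over all distributional solutions in $\Om$.

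\subsubsection{Needles} Take $\zeta\in\CC^n$ with $|\zeta|=1$, a unit vector $\nu\in\R^n$ with $\im\zeta=|\im\zeta|\,\nu$, and $\delta\in(0,1]$. The \emph{needle} with centre $\zeta$, axis $\nu$ and thickness $\delta$ is the ellipsoid
\[
\Nd:=\{\zeta+\tau\nu+\delta w:\ \tau\in\CC,\ w\in\CC^n,\ w\cdot\nu=0,\ |\tau|^2+|w|^2<1\}.
\]
Its dilation by $\theta$ about the centre is denoted by $\theta\Nd$.

\subsubsection{The division exponent} Given $r\in\R$, we say that $(\mathrm D_r)$ holds if there are $C>0$ and $\theta\in(0,1)$ with the following property. For every needle $\Nd$ and every holomorphic $G\colon\Nd\to\CC^N$ there is a holomorphic $G'\colon\theta\Nd\to\CC^N$ with
\begin{equation}\tag{$\mathrm D_r$}
PG'=PG,\qquad\sup_{\theta\Nd}|G'|\le C\delta^{-r}\sup_{\Nd}|PG|.
\end{equation}
The \emph{division exponent} $\rho(\B)$ is the infimum of these $r$.

\begin{theorem}\label{thm:main}
Let $\B$ have constant rank and order $k$. Then $\rho(\B)$ is a nonnegative rational number, and the infimum is attained. For every strongly convex $\Om$ and every $s\in\R$ the following are equivalent.
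\begin{itemize}
\item[(a)] $s\le k-\rho(\B)/2$.
\item[(b)] There is $C$ such that, for every distribution $u$ on $\Om$ with $\B u\in L^2(\Om)$, some $v\in H^s(\Om)$ satisfies
\[
\B v=\B u,\qquad\|v\|_{H^s(\Om)}\le C\|\B u\|_{L^2(\Om)}.
\]
\item[(c)] There is $C$ such that $\inf_{\B h=0}\|u-h\|_{H^s(\Om)}\le C\|\B u\|_{L^2(\Om)}$ for all $u\in C^\infty(\overline\Om)$.
\end{itemize}
Moreover, the condition $j\le k-\rho(\B)/2$ is necessary for \eqref{eq:question} for each $p\in[1,\infty]$, and it is sufficient for $p=2$.
\end{theorem}

The loss $\rho/2$ can exceed the order. For $n\ge3$ and an integer $r\ge1$, let $\B_r$ act on $u=(u_1,\dots,u_r)\colon\R^n\to\CC^r$, with components
\begin{equation}\label{eq:Br}
(\de_1+i\de_2)u_l,\qquad\de_3u_l-\de_1u_{l+1},\qquad\de_4u_l,\dots,\de_nu_l\qquad(1\le l\le r),
\end{equation}
where $u_{r+1}:=0$. This operator is elliptic.

\begin{theorem}\label{thm:counter}
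Let $n\ge3$.
\begin{itemize}
\item[(a)] For the first order elliptic operator $\B_3$, inequality \eqref{eq:question} with $j=0$ fails on every strongly convex domain, for every $p\in[1,\infty]$.
\item[(b)] For every $k\ge1$ there is an elliptic operator of order $k$ such that, for every bounded $C^2$ domain $\Om$ and every $j\ge0$, there is no $C$ with
\[
\inf_{\B h=0}\|\nabla^j(u-h)\|_{L^1(\Om)}\le C\|\B u\|_{L^\infty(\Om)}\quad\text{for all }u\in C^\infty(\overline\Om).
\]
\end{itemize}
\end{theorem}

Since $(\mathrm D_r)$ is a local property of the symbol, the exponent can be computed in concrete cases.

\begin{proposition}\label{prop:values}
The following hold.
\begin{itemize}
\item[(a)] If $n=2$, then $\rho(\B)=0$ for every constant rank operator.
\item[(b)] $\rho(\dbar)=1$ for $\dbar$ acting on functions of at least two complex variables.
\item[(c)] $\rho(\B_r)=r$.
\item[(d)] There is a second order elliptic operator on $\R^4$ with $\rho=3/2$. It gains exactly $5/4$ derivatives.
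\end{itemize}
\end{proposition}

\begin{remark}
Theorem \ref{thm:counter} affects existence in $BV^\B$. Let $\B=\B_3$, let $\Om$ be a ball and let $Y$ be the $L^1$ closure of $\B C^\infty(\overline\Om)$. By the open mapping theorem, some $f\in Y$ is not of the form $\B u$ with $u\in L^1(\Om)$. Hence the convex linear growth functional $\int_\Om\sqrt{1+|\B u-f|^2}$ does not attain its infimum $|\Om|$ on $BV^\B(\Om)$.
\end{remark}

\begin{remark}
The proof reduces $(\mathrm D_r)$ to a finite dimensional semialgebraic problem, see \eqref{eq:finite}. For $p\ne2$ we only prove the necessary condition in Theorem \ref{thm:main}, and we do not claim that it is sufficient.
\end{remark}

\subsection{Comparison with the known cases}
Inequalities of the type \eqref{eq:question} are known for complex elliptic operators \cite{Smi70,GR19,BDG20}, and for a class of operators of maximal rank \cite{Arr21}. No derivative is lost there. The classical example with a loss is $\dbar$, which gains one half of a derivative by the work of Kohn \cite{Koh63}, and no more. Extending that theory to general overdetermined elliptic systems was part of Spencer's programme \cite{Spe69}. The results in this direction that we know assume additional structure, such as simple characteristics or the $\delta$-estimate \cite{GS70,Mac71}. The fundamental principle (see \cite{Pal70} and \cite[Chapter 7]{Hor90}) needs no structure, but its proof loses an unspecified number of derivatives.

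We follow the outline of H\"ormander's proof of that principle: divide locally by $P$, then glue with $L^2$ estimates for $\dbar$ along a free resolution, as in \cite{Hor67}. With a fixed choice of generators, each step of the resolution costs derivatives. The point of this paper is that the gluing can be done with no loss at all. We show that division on an ellipsoid has a constant \emph{independent of the ellipsoid}, provided that the generators are orthonormalised on it (Lemma \ref{lem:uniform}). The proof is in the spirit of Douady's link between flatness and privileged neighbourhoods \cite{Dou66}. The terms of the resolution then become Hermitian bundles of bounded curvature, and this curvature is absorbed by a high power of the distance from $\de\Om$. Interior regularity removes the weight.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the uniform division lemma and the Fourier description of weighted spaces on $\Om$. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. Section \ref{sec:examples} contains the proofs of Theorem \ref{thm:counter}, which is elementary, and of Proposition \ref{prop:values}.

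\section{Framework and Preliminaries}\label{sec:prelim}
\subsection{General notation}
We write $\zeta=\xi+i\eta$, $\jb\zeta=\sqrt{1+|\zeta|^2}$ and $D=-i\nabla$. The dot product and the pairing of distributions are bilinear. We set $\hat\phi(\zeta)=\int e^{-ix\cdot\zeta}\phi\,dx$, so that the transpose of $\B$ satisfies $\widehat{\B^t\psi}=(-i)^kP\hat\psi$. The relation $X\lesssim Y$ stands for $X\le CY$, and $X\approx Y$ for $X\lesssim Y\lesssim X$.

An \emph{ellipsoid} $\E$ is the image of the open unit ball of $\CC^n$ under an invertible complex affine map, and $t\E$ is its dilation about the centre. We put $\|q\|_\E^2:=\fint_\E|q|^2$. If $q$ is a polynomial of degree at most $d$, then
\begin{equation}\label{eq:poly}
\sup_{t\E}|q|\approx\|q\|_\E,\qquad\sup_\E|q|\cdot\sup_{\E/2}|G|\lesssim\sup_\E|qG|,
\end{equation}
where in the second estimate $q$ is scalar and $G$ is holomorphic on $\E$. Both are standard on the ball. By affine invariance the constants depend only on $n$, $d$ and $t$.

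\subsection{The symbol near real frequencies}
By Decell's formula (see \cite{Rai19}), the Moore--Penrose inverse of $\Bhat[\xi]$ is $S(\xi)/a(\xi)$ for $\xi\in\R^n\setminus\{0\}$. Here $S$ is a homogeneous polynomial matrix, and $a$ is a homogeneous polynomial with no zeros in $\R^n\setminus\{0\}$. Thus
\begin{equation}\label{eq:decell}
\Bhat S\Bhat=a\Bhat\quad\text{on }\CC^n.
\end{equation}
Set $P^\dagger:=S^T/a$. There is $c_0\in(0,1/4)$ such that
\begin{equation}\label{eq:nearreal}
PP^\dagger P=P\quad\text{and}\quad|P^\dagger(\zeta)|\lesssim|\zeta|^{-k}\qquad\text{if }\zeta\ne0\text{ and }|\eta|\le4c_0|\zeta|.
\end{equation}

\subsection{Tools from complex analysis}\label{subsec:tools}
Let $W$ be a finite dimensional complex vector space and let $M$ be a submodule of the $\CC[\zeta]$-module $W[\zeta]$. We write $M_{\le d}$ for its elements of degree at most $d$, and $M(\E)$ for the finite combinations of its elements with coefficients holomorphic on $\E$. We use four classical facts.
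\begin{itemize}
\item[(T1)] If $M$ is the kernel of a polynomial matrix $Q$, then $M(\E)$ is the set of holomorphic solutions of $QF=0$ on $\E$. This is flatness together with Cartan's Theorem B, see \cite[Chapter 7]{Hor90}.
\item[(T2)] This kernel is generated in degrees bounded in terms of $n$ and of the size and degree of $Q$ \cite{Her26}.
\item[(T3)] Given finitely many polynomial matrices, there are arbitrarily small polydiscs $\Delta$ centred at $0$, and for each a constant $C_0$, with this property. If $Q$ is one of the matrices, $F$ is bounded and holomorphic on $\Delta$, and the germ of $F$ at $0$ is in the image of $Q$, then $F=QG$ on $\Delta$ with $G$ holomorphic and $\sup_\Delta|G|\le C_0\sup_\Delta|F|$. This is Cartan's theorem on privileged neighbourhoods, see \cite{Car44} and \cite[Section II.D]{GR65}.
\item[(T4)] Let $\omega$ be a K\"ahler form on $\CC^n$, and give $\CC^n\times W$ a smooth Hermitian metric with curvature at least $\omega\otimes\Id$ in the sense of Nakano. Then every square integrable $\dbar$-closed $W$-valued $(0,q)$-form $f$, $q\ge1$, equals $\dbar\alpha$ with $\int|\alpha|_\omega^2\le\int|f|_\omega^2$. The integrals are taken with respect to Lebesgue measure. This is \cite[Th\'eor\`eme 4.1]{Dem82} applied to $f\wedge d\zeta_1\wedge\dots\wedge d\zeta_n$.
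\end{itemize}

\subsection{Uniform division on ellipsoids}

\begin{lemma}\label{lem:uniform}
Given integers $n,w,e$, there are $d\ge e$, $\theta\in(0,1)$ and $C$ with the following property. Let $W$ be a Hermitian space of dimension $w$, let $M\subset W[\zeta]$ be generated in degrees at most $e$, let $\E$ be an ellipsoid, and let $F\in M(\E)$. Then there is a holomorphic map $\zeta\mapsto p_\zeta$ from $\theta\E$ to $M_{\le d}$ such that
\[
F(\zeta)=p_\zeta(\zeta),\qquad\|p_\zeta\|_\E\le C\sup_\E|F|\qquad\text{for all }\zeta\in\theta\E.
\]
\end{lemma}
\begin{proof}
The class of modules is invariant under affine maps of $\CC^n$, so we may take $\E$ to be the unit ball and $W=\CC^w$. Suppose that for each $i$ the statement with $d=C=1/\theta=i$ fails for some module $M^i$.

\textbf{Step 1.} Along a subsequence, for every $l$ the spaces $M^i_{\le l}$ eventually have constant dimension and converge in the Grassmannian to a space $Y_l$. We have $Y_l+\sum_j\zeta_jY_l\subset Y_{l+1}$. After homogenisation, $\bigoplus_lY_l$ is therefore a graded submodule of $\CC[\zeta_0,\zeta]^w$, and it is finitely generated. Let $\mathcal P_l$ denote the polynomials of degree at most $l$. We obtain finitely many $q_j\in Y_{d_j}$ such that the matrix $Q$ with columns $q_j$ maps $\bigoplus_j\mathcal P_{l-d_j}$ onto $Y_l$, for every $l$.

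Choose $q^i_j\in M^i_{\le d_j}$ converging to $q_j$, and let $Q^i$ have columns $q_j^i$. Fix $l$. By lower semicontinuity of the rank, for large $i$ the map
\[
Q^i\colon\bigoplus_j\mathcal P_{l-d_j}\to M^i_{\le l}
\]
is onto and has the same rank as its limit. In particular the kernels converge. Taking $l=e$, we see that the columns of $Q^i$ generate $M^i$. Let the columns of $R$ generate the kernel of $Q$. Taking $l$ large, we find polynomial matrices $R^i\to R$ of bounded degree with $Q^iR^i=0$.

\textbf{Step 2.} Let $\Delta\Subset\E$ and $C_0$ be given by (T3) for $Q$ and $R$, and let $\|\cdot\|$ be the supremum norm on $\Delta$. Any $F\in M^i(\E)$ is of the form $Q^iG$ with $\|G\|<\infty$. By (T3), $QG=QG_1$ with
\[
\|G_1\|\le C_0\|QG\|\le C_0\|F\|+C_0\|Q-Q^i\|\,\|G\|.
\]
By (T1) and (T3), $G-G_1=RH$ with $\|H\|\lesssim\|G\|$. The function
\[
G':=G-R^iH=G_1+(R-R^i)H
\]
satisfies $Q^iG'=F$ and, for large $i$, $\|G'\|\le C_0\|F\|+\frac12\|G\|$. Iterating, we find a solution of $Q^iG=F$ with $\|G\|\le3C_0\|F\|$. For large $i$, the map $p_\zeta:=\sum_jG_j(\zeta)q^i_j$ contradicts the choice of $M^i$.
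\end{proof}

Apply the lemma to the module generated by the columns of $P$, and let $V\ne\{0\}$ be the resulting space $M_{\le d}$. For $t\in(0,1]$ define
\[
\kappa_t(\E):=\sup_{q\in V,\ \|q\|_\E=1}\ \inf\Big\{\sup_{t\E}|G|:\ G\text{ holomorphic on }t\E,\ PG=q\Big\}.
\]

\begin{corollary}\label{cor:kappa}
For all $c,t\in(0,1]$ there are $\theta$ and $C$ such that, for every ellipsoid $\E$ and every holomorphic $G$ on $c\E$, there is a holomorphic $G'$ on $\theta\E$ with
\[
PG'=PG,\qquad\sup_{\theta\E}|G'|\le C\kappa_t(\E)\sup_{c\E}|PG|.
\]
Property $(\mathrm D_r)$ holds if and only if there is $t$ such that $\kappa_t(\Nd)\lesssim\delta^{-r}$ for all needles. Furthermore, for each $t$,
\begin{equation}\label{eq:trivial}
1\lesssim\kappa_t(\Nd)\lesssim\delta^{-d}.
\end{equation}
\end{corollary}
\begin{proof}
Apply Lemma \ref{lem:uniform} to $PG$ on $c\E$, expand $p_\zeta$ in an orthonormal basis of $(V,\|\cdot\|_\E)$, and divide each element of the basis by $P$. This gives the first claim, and with \eqref{eq:poly} the second. The lower bound in \eqref{eq:trivial} holds because $P$ is bounded on $\{|\zeta|<2\}$, which contains all needles. For the upper bound, fix a linear map $q\mapsto G$ from $V$ to polynomials with $PG=q$, and note that the coefficients of $q$ are $O(\delta^{-d}\|q\|_\Nd)$.
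\end{proof}

\subsection{Geometry of $\Om$ and of the frequency space}
Let $\Om$ be a bounded $C^2$ domain, let $y\in\de\Om$ have outer normal $\nu$, and let $x^\perp$ be the component of $x$ orthogonal to $\nu$. By the interior ball condition there is $c=c(\Om)\in(0,1/10)$ such that, for all $\lambda\ge1$,
\begin{equation}\label{eq:box}
T:=\big\{x:\ c/\lambda<(y-x)\cdot\nu<2c/\lambda,\ |(x-y)^\perp|<c/\sqrt\lambda\big\}\subset\Om.
\end{equation}
Its volume is $|T|\approx\lambda^{-(n+1)/2}$. If $\Om$ is strongly convex, then $(y-x)\cdot\nu\gtrsim|x-y|^2$ on $\Om$. Hence, for $p\in[1,\infty]$,
\begin{equation}\label{eq:cap}
\big\|e^{(x-y)\cdot\eta}\big\|_{L^p(\Om)}\lesssim|T|^{1/p}\qquad\text{if }\eta\cdot\nu\ge c_0\lambda\text{ and }|\eta^\perp|\le\sqrt\lambda.
\end{equation}

The sets dual to these boxes are the unit balls of the Hermitian metric
\[
|w|_\zeta^2:=\frac{|w|^2}{\jb\eta^2}+\frac{|\eta\wedge w|^2}{\jb\eta^3},\qquad\E_\zeta:=\{\zeta+w:|w|_\zeta<1\}.
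\]
The radius of $\E_\zeta$ is $\jb\eta$ along $\CC\eta$, and is comparable to $\jb\eta^{1/2}$ in the orthogonal directions. We have $|\eta|_\zeta\le1$. If $|w|_\zeta,|w'|_\zeta\le1$, then $|w|\le\jb\eta$ and $|w\wedge w'|\lesssim\jb\eta^{3/2}$. It follows that there is $c_1\in(0,1/2)$ with
\begin{equation}\label{eq:slow}
\tfrac12|w|_\zeta\le|w|_{\zeta'}\le2|w|_\zeta\qquad\text{for }\zeta'\in c_1\E_\zeta.
\end{equation}
It also follows that, in affine coordinates in which $\E_\zeta$ is the unit ball, the first and second derivatives of the metric at $\zeta$ are bounded uniformly in $\zeta$.

In the rest of this section $\Om$ is strongly convex and contains $0$. We write $H(\eta):=\sup_{x\in\Om}x\cdot\eta$, and $d_\Om$ for the distance from $\de\Om$.

\begin{lemma}\label{lem:weight}
There is $\Theta\in C^\infty(\R^n)$ such that $\Theta(\eta)=2H(\eta)-\log\jb\eta+O(1)$ and $\Theta''(\eta)[w,w]\approx|w|^2_{i\eta}$ for all $\eta,w\in\R^n$.
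\end{lemma}
\begin{proof}
Take a smooth $\gamma$ which vanishes on $[0,1]$, with $\gamma''>0$ on $(1,\infty)$ and $\gamma'(t)=2-1/t$ for $t\ge2$. Then
\[
(\gamma\circ H)''[w,w]=\gamma''(H)(\nabla H\cdot w)^2+\gamma'(H)H''[w,w].
\]
Strong convexity gives $H''[w,w]\approx|\eta\wedge w|^2/|\eta|^3$. Moreover $\nabla H$ is bounded and $\nabla H\cdot\eta=H\approx|\eta|$. So the Hessian is nonnegative, and it is comparable to $|w|_{i\eta}^2$ on $\{H\ge2\}$. Set $\Theta:=\gamma\circ H+\eps\chi|\eta|^2$, where $\chi$ is a cutoff equal to $1$ on $\{H\le2\}$ and $\eps$ is small.
\end{proof}

For $A>0$ and $j\ge0$ we use the weights
\[
\Phi_{A,j}(\zeta):=A\Theta(\eta)+j\log\jb\zeta^2.
\]
The second term is plurisubharmonic and has bounded oscillation on $c_1\E_\zeta$. By Taylor's formula for the first term, for each $\zeta$ there is a complex affine function $L_\zeta$ with
\begin{equation}\label{eq:gauge}
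e^{-\Phi_{A,j}}\approx|e^{-L_\zeta}|^2\quad\text{on }c_1\E_\zeta,
\end{equation}
with constants independent of $\zeta$.

\subsection{A Paley--Wiener lemma}
Let $d\mu_\Om:=e^{-2H(\eta)}\jb\eta^{-(n+1)/2}\,d\xi\,d\eta$.

\begin{lemma}\label{lem:PW}
The following hold.
\begin{itemize}
\item[(a)] Let $\beta>0$. An entire function $G$ satisfies $\int|G|^2\jb\eta^{2\beta}d\mu_\Om<\infty$ if and only if $G=\hat\phi$, where $\phi$ vanishes outside $\Om$ and $d_\Om^{-\beta}\phi\in L^2(\Om)$. The integral is then comparable to $\|d_\Om^{-\beta}\phi\|_{L^2}^2$.
\item[(b)] Let $\ell\ge1$ be an integer and let $s\le\ell-1$. For $\phi\in H^{-s}(\R^n)$ supported in $\overline\Om$,
\[
\int|\hat\phi|^2\jb\zeta^{-2\ell}\jb\eta^{2(\ell-s)}d\mu_\Om\lesssim\|\phi\|^2_{H^{-s}(\R^n)}.
\]
\end{itemize}
\end{lemma}
\begin{proof}
(a) If the integral is finite, $G$ is square integrable on every tube $\{|\eta|<R\}$. So there is a function $\phi$ such that $G(\cdot+i\eta)$ is the Fourier transform of $e^{x\cdot\eta}\phi$ for all $\eta$. For such $G$, Plancherel's theorem shows that the integral equals $(2\pi)^n\int|\phi|^2I\,dx$, where
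\[
I(x):=\int_{\R^n}e^{-2(H(\eta)-x\cdot\eta)}\jb\eta^{2\beta-(n+1)/2}d\eta.
\]
The function $I$ is infinite outside $\overline\Om$, and is positive and continuous in $\Om$. Let $x\in\Om$ be close to $\de\Om$, and let $\nu_x$ be the normal at the nearest boundary point. Then $H(\nu)-x\cdot\nu\approx d_\Om(x)+|\nu-\nu_x|^2$ for unit vectors $\nu$. In polar coordinates, $I(x)$ is thus bounded above and below by multiples of $\int_1^\infty e^{-ctd_\Om(x)}t^{2\beta-1}dt$, with two values of $c$. Hence $I\approx d_\Om^{-2\beta}$.

(b) If $s$ is a negative integer, use $\jb\eta\le\jb\zeta$, part (a) and Hardy's inequality $\|d_\Om^s\phi\|_{L^2}\lesssim\|\phi\|_{H^{-s}}$. If $s\ge0$ is an integer, Hardy's inequality gives
\[
\|v\|_{H^s(\Om)}\lesssim\sum_{|\alpha|\le s+1}\|d_\Om\de^\alpha v\|_{L^2(\Om)}\quad\text{for }v\in C^\infty(\overline\Om).
\]
By duality $\phi=\sum_{|\alpha|\le s+1}\de^\alpha\phi_\alpha$, where $\phi_\alpha$ vanishes outside $\Om$ and $\|\phi_\alpha/d_\Om\|_{L^2}\lesssim\|\phi\|_{H^{-s}}$. As $\jb\zeta^{s+1-\ell}\jb\eta^{\ell-s}\le\jb\eta$, we conclude by (a) with $\beta=1$. The spaces of $H^{-s}$ distributions supported in $\overline\Om$ form a complex interpolation scale \cite[Section 4.3.2]{Tri78}, which gives the remaining $s$.
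\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
\subsection{Gluing without loss}

\begin{proposition}\label{prop:glue}
For every polynomial matrix $P_0$ there is $A_0$ with the following property. Let $A\ge A_0$, $j\ge0$, $\theta\in(0,c_1]$ and $\Phi:=\Phi_{A,j}$. Let $F$ be entire and let $b\colon\CC^n\to[0,\infty)$ be integrable. Assume that for each $\zeta$ there is a holomorphic $G_\zeta$ on $\theta\E_\zeta$ with
\[
P_0G_\zeta=F,\qquad\sup_{\theta\E_\zeta}|G_\zeta|^2e^{-\Phi}\le b(\zeta).
\]
Then there is an entire $G$ with $P_0G=F$ and $\int|G|^2e^{-\Phi}\le C\int b$, where $C$ is independent of $F$ and $b$.
\end{proposition}
It will matter that $A_0$ does not depend on $j$.
\begin{proof}
\textbf{Step 1.} We build a resolution with moving metrics. Let $W_0$ be the domain of $P_0(\zeta)$, with its Euclidean norm. For $q=1,\dots,n$, let $M_q\subset W_{q-1}[\zeta]$ be the kernel of $P_{q-1}$, let $d_q$ be given by Lemma \ref{lem:uniform} for $M_q$, and set $W_q:=(M_q)_{\le d_q}$. For $p\in W_q$ define
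\[
P_q(\zeta)p:=p(\zeta)\in W_{q-1},\qquad|p|_{q,\zeta}^2:=\fint_{\E_\zeta}|p(w)|^2_{q-1,\zeta}\,dw.
\]
Then $P_q$ is a polynomial matrix and $P_{q-1}P_q=0$. By the mean value inequality,
\begin{equation}\label{eq:contraction}
|P_q(\zeta)p|_{q-1,\zeta}\le|p|_{q,\zeta}.
\end{equation}

An element of $W_q$ is a $W_0$-valued polynomial of bounded degree in $q$ vector variables, and $|\cdot|_{q,\zeta}$ is its normalised $L^2$ norm on $\E_\zeta\times\dots\times\E_\zeta$. By \eqref{eq:slow}, these norms are comparable at all points of $c_1\E_{\zeta_0}$. Use affine coordinates in which $\E_{\zeta_0}$ is the unit ball, and a basis of $W_q$ which is orthonormal at $\zeta_0$. In these coordinates the affine map defining $\E_\zeta$ has bounded first and second derivatives in $\zeta$ at $\zeta_0$, and hence so does the Gram matrix of the basis. The bounds are uniform in $\zeta_0$.

The curvature of $|\cdot|_{q,\zeta}$ is therefore bounded with respect to the K\"ahler form $\omega:=i\de\dbar\,\Theta(\eta)$, which is comparable to $|\cdot|^2_\zeta$ by Lemma \ref{lem:weight}. Since $i\de\dbar\Phi\ge A\omega$, we can fix $A_0$ so that (T4) applies to all the metrics $|\cdot|^2_{q,\zeta}e^{-\Phi}$ when $A\ge A_0$.

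\textbf{Step 2.} We construct cochains. Set $\theta_0:=\theta/4$. Let $\theta_q$ be $\theta_{q-1}/8$ times the factor that Lemma \ref{lem:uniform} gives for $M_q$, and let $\eps:=\theta_n/100$. By \eqref{eq:slow} and \cite[Section 1.4]{Hor83}, there are ellipsoids $\E_i=\E_{\zeta_i}$ such that the sets $\eps\E_i$ have bounded overlap, and a locally finite partition of unity $\chi_i\in C_c^\infty(\eps\E_i)$ with $|d\chi_i|_\omega\lesssim1$. Pick $\zeta_i'\in\eps\E_i$ with $b_i:=b(\zeta_i')\le\fint_{\eps\E_i}b$. Then $g_i:=G_{\zeta_i'}$ is defined on $\theta_0\E_i$.

Consider the tuples $I=(i_0,\dots,i_q)$, $q\le n$, with $\eps\E_{i_0}\cap\dots\cap\eps\E_{i_q}\ne\emptyset$. We claim that there are holomorphic maps $g_I\colon\theta_q\E_{i_0}\to W_q$ such that, for $q\ge1$,
\begin{equation}\label{eq:cochain}
P_qg_I=(\check\delta g)_I:=\sum_{l=0}^q(-1)^lg_{i_0\dots\widehat{i_l}\dots i_q},\qquad|g_I|_{q,\zeta}^2\,e^{-\Phi}\lesssim\sum_{l=0}^qb_{i_l}.
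\end{equation}
Assume that this is done for shorter tuples. By \eqref{eq:slow}, $(\check\delta g)_I$ is defined on $\frac18\theta_{q-1}\E_{i_0}$. It is annihilated by $P_{q-1}$, because $P_0g_i=F$ if $q=1$, and because $\check\delta^2=0$ if $q\ge2$. By (T1) we may apply Lemma \ref{lem:uniform} to $e^{-L}(\check\delta g)_I$, with $L=L_{\zeta_{i_0}}$ and with the norm of $W_{q-1}$ frozen at $\zeta_{i_0}$. Multiplying the result by $e^L$ and using \eqref{eq:poly} and \eqref{eq:gauge}, we obtain $g_I$. The constant is uniform, since that of Lemma \ref{lem:uniform} depends neither on the ellipsoid nor on the Hermitian norm.

\textbf{Step 3.} Define $W_q$-valued $(0,q)$-forms by
\[
f_q:=\sum_Ig_I\,\chi_{i_0}\,\dbar\chi_{i_1}\wedge\dots\wedge\dbar\chi_{i_q}.
\]
From \eqref{eq:cochain}, $\sum\chi_i=1$ and $\sum\dbar\chi_i=0$ we get
\[
P_0f_0=F,\qquad\dbar f_{q-1}=P_qf_q,\qquad\int|f_q|^2e^{-\Phi}\lesssim\sum_ib_i|\eps\E_i|\lesssim\int b.
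\]
Using (T4) and \eqref{eq:contraction}, solve successively
\[
\dbar\alpha_n=f_n,\qquad\dbar\alpha_q=f_q-P_{q+1}\alpha_{q+1}\quad(q=n-1,\dots,1),
\]
with $\int|\alpha_q|^2e^{-\Phi}\lesssim\int b$. The right-hand sides are closed: $f_n$ has top degree, and
\[
\dbar(f_q-P_{q+1}\alpha_{q+1})=P_{q+1}(f_{q+1}-\dbar\alpha_{q+1})=0,
\]
since the last bracket is zero or lies in the image of $P_{q+2}$. The same computation for $q=0$ shows that $G:=f_0-P_1\alpha_1$ is holomorphic. It satisfies $P_0G=F$ and the required bound.
\end{proof}

\subsection{From division to the Poincar\'e inequality}

\begin{proposition}\label{prop:suff}
If $(\mathrm D_r)$ holds, then statement {\rm(b)} of Theorem \ref{thm:main} holds with $s=k-r/2$ on every strongly convex domain.
\end{proposition}
\begin{proof}
By \eqref{eq:trivial} we have $r\ge0$, so $s\le k$. We may assume $0\in\Om$. Fix an integer $\ell\ge k+1$ so large that $A:=2\ell-(n+1)/2$ is admissible in Proposition \ref{prop:glue} both for $P$ and for the row $(1,\zeta_1,\dots,\zeta_n)$. Since $\B$ is homogeneous, it suffices to prove the statement on the dilated domain $U:=A\Om$. By Lemma \ref{lem:weight},
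\begin{equation}\label{eq:weights}
e^{-\Phi_{A,j}}\,d\xi\,d\eta\approx\jb\zeta^{-2j}\jb\eta^{2\ell}\,d\mu_U.
\end{equation}

\textbf{Step 1.} There is $t>0$ such that $\kappa_t(\E_\zeta)\lesssim\jb\eta^{-s}$ for all $\zeta\in\CC^n$.

For $|\zeta|\le1$ this is clear, as $V$ is finite dimensional. If $|\zeta|>1$ and $|\eta|\le2c_0|\zeta|$, take $G=P^\dagger q$ and use \eqref{eq:nearreal} together with $|\zeta|^{-k}\lesssim\jb\eta^{-s}$. In the remaining case $\jb\eta\approx|\zeta|$. The image of $\E_\zeta$ under $w\mapsto w/|\zeta|$ then lies between two fixed dilates of the needle with centre $\zeta/|\zeta|$ and thickness $|\zeta|^{-1/2}$. Corollary \ref{cor:kappa} and the homogeneity of $P$ give $\kappa_t(\E_\zeta)\lesssim|\zeta|^{r/2-k}$.

\textbf{Step 2.} Let $\psi\in C_c^\infty(U,\CC^N)$ and $\phi:=\B^t\psi$. There are functions $\psi_\alpha$ vanishing outside $U$ such that
\begin{equation}\label{eq:dual}
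\phi=\B^t\sum_{|\alpha|\le\ell}D^\alpha\psi_\alpha\ \text{ on }\R^n,\qquad\|d_U^{-\ell}\psi_\alpha\|_{L^2}\lesssim\|\phi\|_{H^{-s}(\R^n)}.
\end{equation}
Indeed, apply Corollary \ref{cor:kappa} to $e^{-L_\zeta}\hat\psi$ on $\frac12c_1\E_\zeta$. By Step 1, \eqref{eq:gauge} and the mean value inequality, the assumption of Proposition \ref{prop:glue} holds for $P_0=P$, $F=P\hat\psi$, $j=\ell$ and
\[
b(\zeta)=C\jb\eta^{-2s}\fint_{c_1\E_\zeta}|\hat\phi|^2e^{-\Phi_{A,\ell}}.
\]
By Fubini's theorem, \eqref{eq:slow}, \eqref{eq:weights} and Lemma \ref{lem:PW}(b), we have $\int b\lesssim\|\phi\|_{H^{-s}}^2$. We obtain an entire $G$ with
\[
PG=P\hat\psi,\qquad\int|G|^2e^{-\Phi_{A,\ell}}\lesssim\|\phi\|^2_{H^{-s}}.
\]

On a small fixed dilate of $\E_\zeta$, one entry of $(1,\zeta_1,\dots,\zeta_n)$ has modulus comparable to $\jb\zeta$. So local division by this row gains a factor $\jb\zeta^{-1}$. We apply Proposition \ref{prop:glue} to this row $\ell$ times, componentwise, with $j=\ell-1,\dots,0$. The result is $G=\sum_{|\alpha|\le\ell}\zeta^\alpha G_\alpha$, with $G_\alpha$ entire and
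\[
\int|G_\alpha|^2\jb\eta^{2\ell}d\mu_U\lesssim\|\phi\|^2_{H^{-s}}.
\]
By Lemma \ref{lem:PW}(a), $G_\alpha=\hat\psi_\alpha$ with $\psi_\alpha$ as in \eqref{eq:dual}.

\textbf{Step 3.} We reduce to data which are smooth in the interior. Let $f:=\B u\in L^2(U)$, extended by zero. There is $v_0\in H^k_{\rm loc}(\R^n)$ with $\widehat{\de^\alpha v_0}=\xi^\alpha a^{-1}S\hat f$ for $|\alpha|=k$. After subtracting a polynomial of degree less than $k$, we have $\|v_0\|_{H^k(U)}\lesssim\|f\|_{L^2}$.

The function $g:=f-\B v_0$ satisfies $\hat g=(\Id-a^{-1}\Bhat S)\hat f$. Hence $\|g\|_{L^2}\le\|f\|_{L^2}$, and $(\Bhat S)(D)g=0$ by \eqref{eq:decell}. In $U$ we have $g=\B(u-v_0)$, so \eqref{eq:decell} also gives
\[
a(D)g=(\Bhat S)(D)g=0\quad\text{in }U.
\]
This is a homogeneous scalar elliptic equation. Interior estimates on a Whitney covering yield
\begin{equation}\label{eq:interior}
\sum_{|\alpha|\le\ell}\|d_U^\ell\,\de^\alpha g\|_{L^2(U)}\lesssim\|f\|_{L^2}.
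\end{equation}

\textbf{Step 4.} For $t\in(\frac12,1)$ let $g_t(x):=g(tx)$. Near $\overline U$, the function $g_t$ is smooth and is the image under $\B$ of a distribution. Mollifying that distribution and using \eqref{eq:dual}, we find
\[
\langle g_t,\psi\rangle=\sum_{|\alpha|\le\ell}\langle(-D)^\alpha g_t,\psi_\alpha\rangle.
\]
By convexity $d_U(tx)\ge t\,d_U(x)$, so \eqref{eq:interior} holds for $g_t$ uniformly in $t$. Letting $t\to1$ gives
\[
|\langle g,\psi\rangle|\lesssim\|f\|_{L^2}\|\B^t\psi\|_{H^{-s}(\R^n)}\quad\text{for all }\psi\in C_c^\infty(U,\CC^N).
\]
By the Hahn--Banach theorem there is $v_1\in H^s(\R^n)$ with $\B v_1=g$ in $U$ and $\|v_1\|_{H^s}\lesssim\|f\|_{L^2}$. Take $v:=v_0+v_1$.
\end{proof}

\subsection{From the Poincar\'e inequality to division}

\begin{proposition}\label{prop:nec}
Let $\Om$ be strongly convex. Assume either statement {\rm(c)} of Theorem \ref{thm:main}, or \eqref{eq:question} for some $p\in[1,\infty]$ and $j=s$. Then $\kappa_{c_0}(\Nd)\lesssim\delta^{-2(k-s)}$ for all needles.
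\end{proposition}
\begin{proof}
In the first case set $p:=2$ and fix an integer $j\ge\max\{s,0\}$. Let $\Nd$ have centre $\zeta$, axis $\nu$ and thickness $\delta$, and let $q\in V$ with $\|q\|_\Nd=1$. Suppose for now that $|\im\zeta|>2c_0$.

\textbf{Step 1.} We build a test function. Let $\lambda:=\delta^{-2}$, let $y\in\de\Om$ have outer normal $\nu$, and let $T$ be as in \eqref{eq:box}. Let $\chi\in C_c^\infty(T)$ be an affine rescaling of a fixed nonnegative bump, with $\int\chi=1$. Define
\[
K(x):=e^{i\lambda(x-y)\cdot\zeta}\chi(x),\qquad\phi_0:=q(D/\lambda)K,\qquad\phi:=(\nu\cdot D/\lambda)^j\phi_0.
\]
The polynomial $(\tau,w)\mapsto q(\zeta+\tau\nu+\delta w)$ has bounded coefficients, and
\[
\phi_0=e^{i\lambda(x-y)\cdot\zeta}\,q\Big(\zeta+\frac{\nu\cdot D}\lambda\,\nu+\delta\frac{D^\perp}{\sqrt\lambda}\Big)\chi.
\]
The exponential is bounded on $T$, because $\im\zeta$ is parallel to $\nu$. Hence $|\nabla^l\phi_0|\lesssim\lambda^l/|T|$ for every $l$. This gives $\|\phi\|_{H^{-\sigma}}\lesssim\lambda^{-\sigma}|T|^{-1/2}$ for integers $\sigma\le j$, and by interpolation for all real $\sigma\le j$.

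\textbf{Step 2.} As $q$ is in the image of $P$, we have $\phi\in\B^tC_c^\infty(\Om)$. So $\phi$ annihilates all solutions of $\B h=0$. Under either assumption we get
\[
|\langle u,\phi\rangle|\lesssim\lambda^{-s}|T|^{-1/p}\|\B u\|_{L^p(\Om)}\quad\text{for }u\in C^\infty(\overline\Om).
\]
The Hahn--Banach theorem gives $\psi\in L^{p'}(\Om)$, or a measure on $\overline\Om$ if $p=\infty$, of norm $O(\lambda^{-s}|T|^{-1/p})$, whose extension by zero solves $\B^t\psi=\phi$ on $\R^n$.

\textbf{Step 3.} Let $\zeta'\in c_0\Nd$. Then $\nu\cdot\im\zeta'\ge c_0$ and $|(\im\zeta')^\perp|\le\delta$, so \eqref{eq:cap} gives
\[
|\hat\psi(\lambda\zeta')|\lesssim\lambda^{-s}e^{\lambda y\cdot\im\zeta'}.
\]
On $T$ we have $|\lambda(x-y)\cdot(\zeta'-\zeta)|\le3/10$, and therefore $|\hat K(\lambda\zeta')|\ge\frac12e^{\lambda y\cdot\im\zeta'}$. Thus
\[
G(\zeta'):=\frac{(-i\lambda)^k\,\hat\psi(\lambda\zeta')}{(\nu\cdot\zeta')^j\,\hat K(\lambda\zeta')}
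\]
is holomorphic on $c_0\Nd$, solves $PG=q$, and satisfies $|G|\lesssim\lambda^{k-s}=\delta^{-2(k-s)}$.

This proves the claim when $|\im\zeta|>2c_0$, and by \eqref{eq:trivial} it forces $s\le k$. For the other needles $\kappa_{c_0}(\Nd)\lesssim1$ by \eqref{eq:nearreal}.
\end{proof}

\subsection{Rationality and conclusion}
By Corollary \ref{cor:kappa} and Propositions \ref{prop:suff} and \ref{prop:nec}, each of the statements (b) and (c) is equivalent to $(\mathrm D_{2(k-s)})$, and \eqref{eq:question} implies $(\mathrm D_{2(k-j)})$. Applying the two propositions in succession on a ball, we also learn that
\begin{equation}\label{eq:fixedradius}
(\mathrm D_r)\quad\Longleftrightarrow\quad\kappa_{c_0}(\Nd)\lesssim\delta^{-r}\text{ for all needles},
\end{equation}
with a radius $c_0$ that does not depend on $r$. The next proposition completes the proof of Theorem \ref{thm:main}.

\begin{proposition}
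There is a rational $\rho\ge0$ such that $(\mathrm D_r)$ holds exactly for $r\ge\rho$.
\end{proposition}
\begin{proof}
Let $d'$ and $C_1$ be constants to be chosen. For a needle $\Nd$ with centre $\zeta$, let $\kappa^*(\Nd)$ be the infimum of the $\kappa>0$ with the following property. For each $q\in V$ with $\|q\|_\Nd=1$ there are a scalar polynomial $g$ and a vector polynomial $G$, of degree at most $d'$, such that
\begin{equation}\label{eq:finite}
PG=gq,\qquad g(\zeta)=1,\qquad\|g\|_\Nd\le C_1,\qquad\|G\|_\Nd\le\kappa.
\end{equation}
We claim that, for suitable $d'$, $C_1$ and $t>0$,
\begin{equation}\label{eq:sandwich}
\kappa_t(\Nd)\lesssim\kappa^*(\Nd)\lesssim\kappa_{c_0}(\Nd).
\end{equation}

For the second inequality put $\kappa:=2\kappa_{c_0}(\Nd)$, and write $q=PG_0$ with $|G_0|\le\kappa$ on $c_0\Nd$. Give $\CC^N\times\CC$ the norm $(\kappa^{-2}|G|^2+|g|^2)^{1/2}$, and let $M$ be the kernel of the matrix $(P,-q)$. By (T2), $M$ is generated in degrees bounded independently of $q$. By (T1), $(G_0,1)\in M(c_0\Nd)$, and its norm is at most $\sqrt2$. Apply Lemma \ref{lem:uniform} and take the polynomial $p_\zeta=(G,g)\in M$ attached to the centre. It has bounded degree and bounded norm, and $g(\zeta)=1$. This fixes $d'$ and $C_1$, and gives $\|G\|_\Nd\lesssim\kappa$.

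For the first inequality, \eqref{eq:finite} implies $|g|\ge1/2$ on $t\Nd$ for some $t=t(n,d',C_1)$. We then use the solution $G/g$.

Let $\Lambda(\delta)$ be the supremum of $\kappa^*$ over the needles of thickness $\delta$. By \eqref{eq:fixedradius}, \eqref{eq:sandwich} and Corollary \ref{cor:kappa}, $(\mathrm D_r)$ holds if and only if $\Lambda(\delta)\lesssim\delta^{-r}$. Moreover $1\lesssim\Lambda(\delta)\lesssim\delta^{-d}$. The conditions \eqref{eq:finite} are semialgebraic in $\zeta$, $\nu$, $\delta$, $\kappa$ and the coefficients of $q$, $g$, $G$. By the Tarski--Seidenberg theorem $\Lambda$ is semialgebraic. Its Puiseux expansion (see \cite{BCR98}) gives $\Lambda(\delta)\approx\delta^{-\rho}$ for a rational $\rho\ge0$.
\end{proof}

\section{Examples}\label{sec:examples}
\subsection{Proof of Theorem \ref{thm:counter}}
Suppose that $\widehat{\B_r}[\xi]v=0$ with $\xi$ real and $v\ne0$. The first and last groups in \eqref{eq:Br} give $\xi_l=0$ for $l\ne3$, and the second then gives $\xi_3=0$. Hence $\B_r$ is elliptic, and so is $\B:=\nabla^{k-1}\B_r$. Let $r\ge k$. If $\B h=0$, then $h$ is smooth and
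\[
\de_3^rh_1=\sum_{l=1}^r\de_3^{r-l}\de_1^{l-1}(\de_3h_l-\de_1h_{l+1})=0.
\]

Translate $\Om$ so that $\Om\subset\{x_1<0\}$ and $0\in\de\Om$. For $\lambda\ge1$ set
\[
u_l:=\lambda^{1-l}e^{\lambda(x_1+ix_2)}\,\de_3^{l-1}(x_3^r),\qquad1\le l\le r.
\]
The only nonzero component of $\B_ru$ is $\de_3u_r=r!\,\lambda^{1-r}e^{\lambda(x_1+ix_2)}$. Therefore
\[
\|\B u\|_{L^p(\Om)}\lesssim\lambda^{k-r}\|e^{\lambda x_1}\|_{L^p(\Om)}.
\]
Let $T$ be as in \eqref{eq:box}, with $y=0$ and $\nu=e_1$. A fixed fraction of $T$ is a union of segments parallel to $e_3$ of length comparable to $\lambda^{-1/2}$. On each of them $\de_1^jh_1$ is a polynomial of degree less than $r$, while $\de_1^ju_1$ is $x_3^r$ times a constant of modulus comparable to $\lambda^j$. So for every $q\in[1,\infty]$,
\[
\inf_{\B h=0}\|\nabla^j(u-h)\|_{L^q(\Om)}\gtrsim\lambda^{j-r/2}|T|^{1/q}.
\]
For (a) take $k=1$, $r=3$ and $q=p$, and use \eqref{eq:cap}. For (b) take $r=2k+n+2$, $q=1$ and $p=\infty$. In both cases the ratio of the two sides is at least a multiple of $\lambda^{1/2}$. \qed

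\subsection{Reduction to a hypersurface}
By Corollary \ref{cor:kappa} and compactness, it is enough to check $(\mathrm D_r)$ for needles whose centre and axis are close to a given pair $(\zeta_0,\nu_0)$, and we may replace $\Nd$ with any fixed small dilate $c\Nd$. This local property depends only on the sheaf generated by the columns of $P$ near $\zeta_0$, which we call the image of $P$. It is not affected by holomorphic changes of basis in $\CC^m$. It holds with $r=0$ wherever $P$ has locally constant rank, in particular at real points. By homogeneity we may allow centres with $|\zeta|\approx1$.

Let $Q$ be a holomorphic matrix on a complex submanifold $X$ through $\zeta_0$. We say that \emph{division by $Q$ on $X$ costs $\delta^{-r}$} if the estimate in $(\mathrm D_r)$ holds for $Q$, with needles replaced by small balls of $X$ of radius $\delta$ centred near $\zeta_0$.

\begin{lemma}\label{lem:slice}
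Let $\zeta_0\notin\R^n$ and $r\ge0$. Suppose that near $\zeta_0$ the image of $P$ is generated by the columns of $p\Id$ and of $Q$, where $p$ is holomorphic, $p(\zeta_0)=0$ and $\de_{\nu_0}p(\zeta_0)\ne0$. Then $(\mathrm D_r)$ holds near $\zeta_0$ if and only if division by $Q$ on $X:=\{p=0\}$ costs $\delta^{-r}$.
\end{lemma}
\begin{proof}
Let $\pi$ be the projection onto $X$ along $\CC\nu$. If $c$ is small and $|\zeta-\zeta_0|\ll c$, both $X\cap c\Nd$ and $\pi(c\Nd)$ lie between two balls of $X$ with centre $\pi(\zeta)$ and radii comparable to $c\delta$.

Assume the bound for $Q$, and let $F$ be in the image of $P$ on $c\Nd$, with $|F|\le1$. On a smaller ball of $X$ write $F=QG$ with $|G|\lesssim\delta^{-r}$. Then $F-Q\cdot(G\circ\pi)$ is $O(\delta^{-r})$ on some $c'\Nd$ and vanishes on $X$. By the maximum principle in the variable $\tau$, its quotient by $p$ is $O(\delta^{-r})$ on $\frac12c'\Nd$. This is $(\mathrm D_r)$.

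Conversely, let $F=QG$ on a ball of $X$ with centre $\zeta$ and radius $\delta$. Then $F\circ\pi$ is defined on $c\Nd$, and it is in the image of $P$ because $F\circ\pi-Q\cdot(G\circ\pi)$ vanishes on $X$. Divide it using $(\mathrm D_r)$ and restrict to $X$.
\end{proof}

We need two elementary costs. Division by a nonempty row of coordinate functions vanishing at $\zeta_0$ costs $\delta^{-1}$, and no less. If $X$ is a linear space and $Q$ is a square polynomial matrix with $\det Q\not\equiv0$, the best constant for division from a ball $\E$ to $\E/2$ is comparable to
\begin{equation}\label{eq:square}
\sup_\E|\adj Q|\Big/\sup_\E|\det Q|.
\end{equation}
The upper bound follows from Cramer's rule and \eqref{eq:poly}. For the lower bound, take for $G$ a column of $\adj Q$.

\subsection{Proof of Proposition \ref{prop:values}}
(a) Near $\zeta_0$, up to a nonvanishing factor, $P$ depends on one variable only. In its Smith normal form, the nonzero entries are powers of a linear form $p$ which vanishes at $\zeta_0$. If a positive power occurs, the rank drops on $\CC\zeta_0$, so this line contains no nonzero real vector. Then $p(\nu_0)\ne0$, and by \eqref{eq:poly} division by $p$ on the nearby needles has bounded cost.

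(b) Here $P$ is a row of at least two independent linear forms with no common real zero other than $0$. At a common zero $\zeta_0$, one of them does not vanish on $\nu_0$. Use it as $p$ in Lemma \ref{lem:slice}. The others are coordin on $X$, so $\rho=1$.

(c) Let $p:=\zeta_1+i\zeta_2$ and $Q:=\zeta_3\Id-\zeta_1J$, where $J$ is a nilpotent Jordan block of size $r$. The image of $P$ is generated by $p\Id$, $Q$ and $\zeta_4\Id,\dots,\zeta_n\Id$. The rank drops only where $p=\zeta_3=\dots=\zeta_n=0$, and there $\zeta_1\ne0$ and $p(\nu_0)\ne0$. We have $\det Q=\zeta_3^r$, and one entry of $\adj Q$ is $\zeta_1^{r-1}$. By \eqref{eq:square}, division by $Q$ on $X_0:=\{p=\zeta_4=\dots=\zeta_n=0\}$ costs exactly $\delta^{-r}$. If $n=3$, Lemma \ref{lem:slice} concludes the proof.

If $n\ge4$, the lower bound follows by restriction to $X_0$. For the upper bound, consider a ball of radius $\delta$ in $\{p=0\}$. If its centre is at distance at least $c\delta$ from $X_0$, with $c$ small, divide by one of $\zeta_4,\dots,\zeta_n$. Otherwise divide by $Q$ on $X_0$, and extend the quotient so that it is independent of $\zeta_4,\dots,\zeta_n$. Divide the remainder by these coordinates, at cost $\delta^{-1}$.

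(d) Write $\R^4=\CC_z\times\CC_y$. For $u=(u_1,u_2)$ let
\[
\B u:=\Big(\nabla\de_{\bar z}u_1,\ \nabla\de_{\bar z}u_2,\ \nabla(\de_{\bar y}u_1+\de_yu_2),\ (\de_z\de_{\bar y}-\de_y^2-2\de_{\bar y}^2)u_2\Big).
\]
Let $\alpha,\beta,w_1,w_2$ be the symbols of $\de_{\bar z},\de_z,\de_y,\de_{\bar y}$, and put $\Gamma:=\beta w_2-w_1^2-2w_2^2$. Away from the origin, the image of $P$ is generated by $\alpha\Id$ and
\[
Q:=\begin{pmatrix}w_2&0\\w_1&\Gamma\end{pmatrix}.
\]
The rank drops on $\{\alpha=w_2\Gamma=0\}$. At a real $\xi\ne0$ with $\alpha=0$ we have $\beta=0$ and $|w_1|=|w_2|\ne0$, so $w_2\Gamma\ne0$. Hence $\B$ is elliptic. Let $\zeta_0$ be a point where the rank drops.

Suppose that $\beta(\zeta_0)\ne0$. Then $\alpha(\nu_0)\ne0$, and Lemma \ref{lem:slice} applies with $p=\alpha$. On a ball of radius $\delta$ in $\{\alpha=0\}$, let $m_1:=\sup|w_2|$ and $m_2:=\sup|\Gamma|$. Both are at least a multiple of $\delta$, since $\Gamma$ is a nondegenerate quadratic form. From $|w_1|^2\lesssim|w_2|+|\Gamma|$ and \eqref{eq:poly}, the ratio \eqref{eq:square} is bounded by a multiple of
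\[
\frac{(m_1+m_2)^{1/2}}{m_1m_2}\lesssim\delta^{-3/2}.
\]
This order is attained on the ball centred at $(\beta,w_1,w_2)=(1,\sqrt\delta,0)$.

Suppose that $\beta(\zeta_0)=0$. Then exactly one of $w_2$ and $\Gamma$ vanishes at $\zeta_0$; call it $p$. After a change of basis, the image of $P$ is generated by $e_1$, $\alpha e_2$ and $pe_2$. On the plane $\{\alpha=\beta=0\}$, the function $p$ has a simple zero along $\CC\zeta_0$. The real vector $\nu_0$ lies in this plane but not on this line, so $\de_{\nu_0}p(\zeta_0)\ne0$. Since $\alpha$ is a coordinate on $\{p=0\}$, Lemma \ref{lem:slice} gives the cost $\delta^{-1}$.

Therefore $\rho(\B)=3/2$, and by Theorem \ref{thm:main} the optimal gain is $2-3/4=5/4$. \qed

\end{document}
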